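\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{\operatorname{Cl}}

\title{On the inverse problem for unit fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an inverse theorem for $\sum_{n\le N}e(t/n)$ with no restriction on the size of the integer $t$. The sum can have size $\delta N$ only if $\gg\delta^{O(1)}N$ of the integers $n\le N$ divide a single integer close to a small multiple of $t$. We deduce a necessary and sufficient condition for the residues of a profinite integer to be equidistributed. The method also gives an asymptotic formula for the largest Kloosterman sum of length $(\log q)^\kappa$, a sharp density theorem for unit fractions modulo a prime, and Gowers uniformity of every order in almost all short intervals.
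\end{abstract}

\maketitle

\section{Introduction}

Croot \cite{Cro03}, Bloom \cite{Blo25}, and Liu and Sawhney \cite{LS} settled a series of questions of Erd\H{o}s and Graham \cite{EG80} on unit fractions by Fourier analysis. Each of these proofs turns on an inverse problem: describe the integers $t$ for which the points $t/n$, with $n\le N$, are badly distributed modulo $1$. The frequency $t$ may be exponentially large in a power of $N$, which is far outside the range of the methods of van der Corput and Vinogradov.

There is one evident source of bad distribution. An integer close to $t$, or to a small multiple of $t$, may be divisible by many of the $n$. The papers above show that divisibility is the only explanation in the extreme situation where nearly all of the relevant points $t/n$ are very close to integers. Our main result is that, on the interval $[1,N]$, it is the only explanation for even a small bias.

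\begin{theorem}\label{thm:main}
Let $N$ be sufficiently large and let $(\log N)^{-1/300}\le\delta\le1$. Suppose that $t$ is an integer with
\[\bigg|\sum_{n\le N}e\Big(\frac tn\Big)\bigg|\ge\delta N.\]
Then there are integers $1\le v\ll\delta^{-5}$ and $|u|\ll\delta^{-10}N$ such that
\[\big|\{n\le N: n\mid vt-u\}\big|\gg\delta^6N.\]
All implied constants are absolute.
\end{theorem}

\begin{remark}
By the sieve, the primes $p\le N$ not dividing $vt-u$ have reciprocal sum at most $6\log(1/\delta)+O(1)$. Thus $t$ is congruent to one rational number modulo almost every prime. This parallels Hal\'asz's theorem, by which a multiplicative function with large mean is close to one function $n^{i\tau}$ at almost every prime.
\end{remark}

Since the size of $t$ plays no role, we may take $t$ to be a profinite integer. This is a sequence of classes $t_n\in\Z/n\Z$ with $t_n\equiv t_m\pmod m$ whenever $m\mid n$. Kowalski and Soundararajan \cite{KS21}, generalizing work of Hooley \cite{Hoo64}, showed that sets built by the Chinese remainder theorem equidistribute when there are at least two classes modulo many primes. With a single class for each modulus their mechanism is unavailable. We obtain a complete criterion in this case.

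\begin{theorem}\label{thm:weyl}
Let $(t_n)$ be a profinite integer. The sequence $(t_n/n)_{n\ge1}$ is equidistributed modulo $1$ if and only if, for every fixed integer $v\ge1$,
\begin{equation}\label{eq:criterion}
\max_{u\in\Z,\ |u|\le N}\big|\{n\le N: vt_n\equiv u\ (\mathrm{mod}\ n)\}\big|=o(N).
\end{equation}
\end{theorem}

For example, \eqref{eq:criterion} holds if $t_p^2\equiv-1\pmod p$ for all primes $p\equiv1\pmod4$, however the roots and the remaining classes are chosen. Indeed, if $vt_p\equiv u\pmod p$ for such a prime then $p\mid u^2+v^2$, and Lemmas~\ref{lem:sieve} and~\ref{lem:divisors} apply.

Our next result concerns short Kloosterman sums. Let $q$ be prime and let $\bar n$ be the inverse of $n$ modulo $q$. Bourgain and Garaev \cite{BG14} proved that $\sum_{n\le N}e(b\bar n/q)=o(N)$ when $q\nmid b$ and $N>\exp((\log q)^{2/3}(\log\log q)^3)$. We determine the largest of these sums for every length, up to an error $o(N)$. Write $\Psi(N,y)$ for the number of $n\le N$ with no prime factor exceeding $y$, and $\rho$ for the Dickman function.

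\begin{theorem}\label{thm:kloosterman}
Uniformly for primes $q$ and integers $2\le N<q$,
\[\max_{1\le b<q}\bigg|\sum_{n\le N}e\Big(\frac{b\bar n}q\Big)\bigg|=\Psi(N,\log q)+O\bigg(\frac N{(\log N)^{1/200}}\bigg).\]
In particular, if $\kappa>0$ is fixed and $N=\lfloor(\log q)^\kappa\rfloor$, then the maximum is $(\rho(\kappa)+o(1))N$.
\end{theorem}

A constant factor is therefore saved already at length $(\log q)^{1+\eps}$, and the constant is exact. Granville and Soundararajan \cite{GS01} conjectured that smooth numbers govern the largest short character sums in the same way.

Sums of inverses modulo $q$ arise when one writes $b/q$ as a sum of unit fractions with small denominators \cite{BE76,LS}. Subtracting $\sum_{n\in B}1/(qn)$ removes $q$ from the denominator precisely when $\sum_{n\in B}\bar n\equiv b\pmod q$. Theorem~\ref{thm:kloosterman} gives the exact density which guarantees that this is possible.

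\begin{theorem}\label{thm:density}
Fix $\kappa>1$ and $\eps>0$. Let $q$ be a large prime, let $N=\lfloor(\log q)^\kappa\rfloor$, and let $A\subseteq[1,N]$ satisfy $|A|\ge(\rho(\kappa)+\eps)N$. Then every class modulo $q$ equals $\sum_{n\in B}\bar n$ for $(1+o(1))2^{|A|}/q$ subsets $B\subseteq A$. On the other hand, there is such a set $A$ of size $(\rho(\kappa)+o(1))N$ for which only $o(q)$ classes are represented.
\end{theorem}

Finally, divisibility is also the only obstruction to uniformity of higher order, even in short intervals. The normalized Gowers norms $\|\cdot\|_{U^k(I)}$ are recalled in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:gowers}
For each $k\ge1$ there is $c_k>0$ with the following property. Let $N$ be large in terms of $k$, let $\exp((\log\log N)^{300})\le H\le N$, and put $K=\exp((\log H)^{1/8})$. For every integer $t$ there are integers $1\le v\le K$ and $|u|\le N^{O_k(1)}$ such that
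\begin{equation}\label{eq:gowers}
\frac1N\int_0^N\big\|1_{n\notin\mc S}\,e(t/n)\big\|_{U^k(x,x+H]}\,dx\ll_k(\log H)^{-c_k}.
\end{equation}
Here $\mc S$ consists of the positive integers whose prime factors exceeding $K$ all divide $vt-u$. Moreover, if $q>2N$ is prime and $1\le b<q$, then
\begin{equation}\label{eq:gowers-q}
\frac1N\int_0^N\big\|e(b\bar n/q)\big\|_{U^k(x,x+H]}\,dx\ll_k(\log H)^{-c_k}+\Big(\frac{\log\log q}{\log N}\Big)^{c_k}.
\end{equation}
\end{theorem}

\subsection{Previous work}

The inverse statements in \cite{Cro03,Blo25,LS} apply to quite general sets of denominators, which ours do not, but they require strong concentration. In \cite{LS}, for instance, $t$ must lie within $O(N/\log N)$ of a multiple of $n$ for nearly all relevant $n$. This attaches an integer near $t$ to each of many prime powers, and these integers coincide because their differences have too many prime factors. We borrow that last step. A bias of size $\delta$, however, does not single out any integer near $t$, and our main task is to produce candidates.

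Vinogradov's method bounds $\sum_{n\le N}e(t/n)$ when $\log t$ is at most about $(\log N)^{3/2}$; see \cite{Wal63}. Very short Kloosterman sums were treated by Karatsuba \cite{Kar95}, Korolev \cite{Kor00}, and Bourgain and Garaev \cite{BG14}, and lower bounds are studied in \cite{GSh}. As in Karatsuba's method, we use the fact that a typical integer has prime factors in prescribed ranges. That method then takes moments of order about $\log q/\log N$, which limits its range. We take no such moments.

The use of the fact that an integer has few prime factors to control inverses of small primes goes back at least to Ajtai, Iwaniec, Koml\'os, Pintz and Szemer\'edi \cite{AIKPS}. Two further ideas come from list decoding. These are guessing a codeword on a small random sample, as in \cite{GL89}, and the Johnson bound for Chinese remainder codes, as in \cite{GRS00}. We use Ramar\'e's identity in the manner of \cite{MR16}, and our major arc estimate follows Montgomery and Vaughan \cite{MV77}. The statement of Theorem~\ref{thm:gowers} is modeled on the results for multiplicative functions in \cite{MRTTZ}.

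\subsection{Proof outline}

\subsubsection{The main proposition}
Write a typical $n\le N$ as $a\ell p$, where $\ell<p$ are primes much larger than $\log N$ and much smaller than any power of $N$. If the sum in Theorem~\ref{thm:main} is large, then for many $a$ the integer $x=\lfloor t/a\rfloor$ makes $\E_{\ell,p}\,e(x/(\ell p))$ large.

For most such $x$ the bias survives when $p$ is restricted to a small random sample. The residues of $x$ modulo the sampled primes take few values, so many of our integers $x$ share them. Once these residues are fixed, the average over the sample depends only on $x$ modulo $\ell$, and it is large for only a few classes. Hence two of the integers, say $\lfloor t/a\rfloor$ and $\lfloor t/a'\rfloor$, agree modulo many primes $\ell$.

Their difference can be written as $(t-r)(1/a-1/a')$, where $r$ is a rational of height $N^{O(1)}$. So $t\equiv r$ modulo many $\ell$. Few rationals of this height have that property, however large $t$ is. The integrality of $(t-r)(1/a-1/a')$ then forces $t\equiv r$ modulo most of $a$. Proposition~\ref{prop:main} carries this out with an arbitrary rational in place of $1/a$.

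\subsubsection{The consequences}
The main proposition shows that there is cancellation outside the integers whose large prime factors divide one number $vt-u$. A bilinear estimate on this remaining set gives Theorem~\ref{thm:main}. For Kloosterman sums the relevant primes divide a nonzero integer of size $q^{O(1)}$, which leads to $\Psi(N,\log q)$. For Theorem~\ref{thm:gowers} we apply the main proposition to alternating sums of unit fractions over cubes.

We have not optimized any exponents. Our results do not improve the bounds in \cite{LS} for the reciprocal sum that forces a representation of $1$, or for the largest denominator needed to represent a fraction. The method needs three factors and says nothing about $t/p$ for prime $p$. It also leaves open the joint distribution of $t/n$ and $t/(n+1)$.

\subsection{Notation}
We put $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. The letters $\ell,p,q$ denote primes. The notation $p\sim P$ means $P<p\le2P$, and $\E_{p\sim P}$ is the average over these primes. In $e(b\bar m/Q)$ the inverse is taken modulo $Q$. A rational $r=u/v$ is always written in lowest terms with $v\ge1$, and its height is $\max(|u|,v)$. Implied constants are absolute, except that they may depend on $k$ and on the exponent in a hypothesis such as $|m|\le N^{O(1)}$. They never depend on $t$.

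\section{Preliminaries}\label{sec:prelim}

\subsection{Number theoretic estimates}
We use the prime number theorem and Mertens' estimates freely. We also need the upper bound sieve and the Brun--Titchmarsh inequality \cite[Chapters 2 and 3]{HR74}.

\begin{lemma}\label{lem:sieve}
If $\mc P$ is a set of primes not exceeding $x$, then the number of $n\le x$ with no prime factor in $\mc P$ is $\ll x\exp(-\sum_{p\in\mc P}1/p)$. If $y\ge2d$, then an interval of length $y$ contains $\ll y/(\varphi(d)\log(y/d))$ primes in any reduced class modulo $d$.
\end{lemma}

In particular $\Psi(x,y)\ll x\log y/\log x$ for $x,y\ge2$.

\begin{lemma}\label{lem:divisors}
Let $N$ be large, let $m$ be an integer with $0<|m|\le N^{O(1)}$, and let $D\ge1$. Then $m$ has $O(\log N)$ prime factors, and
\[\sum_{p\mid m}\frac1p\le\log\log\log N+O(1),\qquad\sum_{d\mid m,\ d\ge D}\frac1d\le D^{-1/\log\log N}(\log N)^{O(1)}.\]
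\end{lemma}
\begin{proof}
The first claim is clear. It shows that the primes $p>\log N$ contribute $O(1)$ to the first sum, and Mertens' estimate handles the others. With $\sigma=1/\log\log N$, the second sum is at most $D^{-\sigma}\prod_{p\mid m}(1-p^{\sigma-1})^{-1}$. The logarithm of the product is $\ll\sum_{j\le O(\log N)}j^{\sigma-1}\ll\log\log N$.
\end{proof}

\subsection{Other tools}
The next lemma is the counting argument behind the Johnson bound.

\begin{lemma}\label{lem:johnson}
Let $E_1,\dots,E_n$ be subsets of a finite probability space, each of measure at least $\gamma>0$, and let $c_j\colon E_j\to\{1,\dots,\Lambda\}$ be maps. If $n\ge2\Lambda/\gamma$, then for some $i\ne j$ the maps $c_i$ and $c_j$ agree on a subset of $E_i\cap E_j$ of measure at least $\gamma^2/(2\Lambda)$.
\end{lemma}
\begin{proof}
Let $S\ge n\gamma\ge2\Lambda$ be the sum of the measures of the $E_j$. By Cauchy--Schwarz, the measures of the agreement sets sum to at least $S^2/\Lambda$ over all ordered pairs $(i,j)$. The diagonal contributes $S\le S^2/(2\Lambda)$. So the other pairs contribute at least $n^2\gamma^2/(2\Lambda)$.
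\end{proof}

Hoeffding's inequality states that if $Z_1,\dots,Z_s$ are independent copies of a complex random variable $Z$ with $|Z|\le1$, then
\begin{equation}\label{eq:hoeffding}
\mathbb P\bigg[\bigg|\frac1s\sum_{i\le s}Z_i-\E Z\bigg|\ge\eta\bigg]\le4e^{-\eta^2s/4}.
\end{equation}

For finitely supported $g\colon\Z\to\mathbb C$, define
\[\|g\|_{U^k}^{2^k}=\sum_{n\in\Z,\ h\in\Z^k}\ \prod_{\sigma\in\{0,1\}^k}\mc C^{|\sigma|}g(n+\sigma\cdot h),\]
where $\mc C$ is complex conjugation and $|\sigma|=\sum_i\sigma_i$. This is a seminorm, and it satisfies the Gowers--Cauchy--Schwarz inequality \cite[Chapter 11]{TV06}:
\begin{equation}\label{eq:gcs}
\bigg|\sum_{n,h}\prod_\sigma\mc C^{|\sigma|}g_\sigma(n+\sigma\cdot h)\bigg|\le\prod_\sigma\|g_\sigma\|_{U^k}.
\end{equation}
For an interval $I$ of length $|I|\ge2$ we have $\|1_I\|_{U^k}^{2^k}\asymp|I|^{k+1}$. We put $\|g\|_{U^k(I)}=\|g1_I\|_{U^k}/\|1_I\|_{U^k}$.

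\section{Proof of the main proposition}\label{sec:main}

We begin with the sampling argument. It makes no assumption on the size of the integers involved.

\begin{lemma}\label{lem:decode}
There are absolute constants $C,c>0$ with the following property. Let $0<\delta\le1/2$, $L\ge100$ and $P\ge L^2$, and let $|w(\ell,p)|\le1$. Suppose that $J\ge\exp(C\delta^{-4}\log L\log P)$ and that the integers $x_1,\dots,x_J$ satisfy
\[\Big|\E_{\ell\sim L}\E_{p\sim P}\,w(\ell,p)\,e\Big(\frac{x_j}{\ell p}\Big)\Big|\ge\delta\qquad(1\le j\le J).\]
Then for some $j\ne j'$ a proportion at least $c\delta^8$ of the primes $\ell\sim L$ divide $x_j-x_{j'}$.
\end{lemma}
\begin{proof}
Put $\eta=\delta^2/64$ and $s=\lceil C_1\delta^{-4}\log L\rceil$, where $C_1$ is a large constant. For $\ell\sim L$ and $y\in\Z/\ell\Z$ let $\mu_\ell(y)=\E_{p\sim P}\,e(y\bar p/\ell)$. By Lemma~\ref{lem:sieve}, each class modulo $\ell$ contains a proportion $O(1/\ell)$ of the primes $p\sim P$. Parseval's identity therefore gives
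\begin{equation}\label{eq:parseval}
\sum_{y\bmod\ell}|\mu_\ell(y)|^2\ll1.
\end{equation}

\textbf{Choosing a sample:} Choose primes $p_1,\dots,p_s\sim P$ independently and uniformly. By \eqref{eq:hoeffding} and a union bound, with probability at least $9/10$ we have
\begin{equation}\label{eq:sample}
\bigg|\frac1s\sum_{i\le s}e\Big(\frac{y\bar p_i}\ell\Big)-\mu_\ell(y)\bigg|\le\eta\qquad\text{for all $\ell\sim L$ and $y\in\Z/\ell\Z$.}
\end{equation}
Let
\[G_j(\ell)=\frac1s\sum_{i\le s}w(\ell,p_i)\,e\Big(\frac{x_j}{\ell p_i}\Big).\]
For each $j$, \eqref{eq:hoeffding} shows that $|\E_{\ell\sim L}G_j(\ell)|\ge\delta/2$ with probability at least $9/10$. By Markov's inequality, we can fix a sample for which \eqref{eq:sample} holds and this lower bound holds for at least half of the $j$.

Among these indices there is a set $\mc J$ of size at least $J/(2(2P)^s)$ on which $x_j$ is constant modulo each $p_i$. Let $x_*$ be one of the $x_j$ with $j\in\mc J$. For $j\in\mc J$ each $p_i$ divides $x_j-x_*$. Hence $G_j(\ell)=F_\ell(x_j-x_*)$, where
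\[F_\ell(y)=\frac1s\sum_{i\le s}w(\ell,p_i)\,e\Big(\frac{x_*}{\ell p_i}\Big)e\Big(\frac{y\bar p_i}\ell\Big)\]
is a function on $\Z/\ell\Z$ which does not depend on $j$.

\textbf{Bounding the lists:} Let $Y_\ell=\{y\in\Z/\ell\Z:|F_\ell(y)|\ge\delta/4\}$. For $y\in Y_\ell$ choose $\xi_y$ of modulus $1$ with $\xi_yF_\ell(y)=|F_\ell(y)|$. By Cauchy--Schwarz and \eqref{eq:sample},
\[\frac{\delta^2}{16}|Y_\ell|^2\le\frac1s\sum_{i\le s}\bigg|\sum_{y\in Y_\ell}\xi_y\,e\Big(\frac{y\bar p_i}\ell\Big)\bigg|^2\le\sum_{y,y'\in Y_\ell}\big(|\mu_\ell(y-y')|+\eta\big).\]
By \eqref{eq:parseval}, $|\mu_\ell|$ exceeds $\eta$ at only $O(\eta^{-2})$ points. So the right side is at most $2\eta|Y_\ell|^2+O(\eta^{-2}|Y_\ell|)$. As $2\eta=\delta^2/32$, it follows that $|Y_\ell|\ll\delta^{-6}$.

\textbf{Finding an agreement:} For $j\in\mc J$ let $E_j$ be the set of $\ell\sim L$ with $x_j-x_*\in Y_\ell$. Since $|G_j|\le1$ and $\E_\ell|G_j(\ell)|\ge\delta/2$, the set $E_j$ has density at least $\delta/4$. Number the elements of each $Y_\ell$, and let $c_j(\ell)$ be the number given to $x_j-x_*$. Apply Lemma~\ref{lem:johnson} with $\gamma=\delta/4$ and $\Lambda\asymp\delta^{-6}$. This needs $|\mc J|\ge8\Lambda/\delta$, which holds when $C$ is large enough.
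\end{proof}

We now fix notation for the rest of the paper. Let $k,N,H$ be as in Theorem~\ref{thm:gowers}; for the other theorems we take $k=1$ and $H=N$. Put
\[\lambda=\lfloor(\log H)^{1/100}\rfloor,\qquad K=\exp((\log H)^{1/8}).\]
Then
\begin{equation}\label{eq:parameters}
\log\log N\ll\lambda^{1/3},\qquad\lambda^{100}\le\log N,\qquad\lambda^{25/2}\le\log K\le\lambda^{13}.
\end{equation}
Call $(L,P)$ \emph{admissible} if $L=2^i$ and $P=2^j$ for integers $\lambda\le i<\lambda^2$ and $\lambda^3\le j<\lambda^4$. For such a pair $P\ge L^2$ and $4LP\le e^{\lambda^4}<K$, and there are at least $(\log N)^2$ primes $\ell\sim L$.

Fix an integer $t$. Call a rational $z$ \emph{biased} if
\begin{equation}\label{eq:biased}
\Big|\E_{\ell\sim L}\E_{p\sim P}\,1_{\ell p\le M}\,e\Big(\frac{tz}{\ell p}\Big)\Big|\ge\frac1\lambda
\end{equation}
for some admissible $(L,P)$ and some real $M$. For $r=u/v$ put $T_r=vt-u$, which is coprime to $v$. For rationals $r$ and $z_0$ define the \emph{cluster}
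\[\Cl(r,z_0)=\{z\in\Q:(t-r)(z-z_0)\in\Z\text{ and }|r(z-z_0)|<1\}.\]

\begin{proposition}\label{prop:main}
There is a set $\mc R$ of $O(\lambda^{10})$ rationals of height $N^{O(1)}$, containing $0$, with the following property. The biased rationals of height at most $N^{2^k+1}$ are covered by at most $e^{\lambda^{11}}$ clusters $\Cl(r,z_0)$, where $r\in\mc R$ and $z_0$ has height at most $N^{2^k+1}$.
\end{proposition}
\begin{proof}
Let $Z=2N^{2(2^k+1)}$ and $\gamma=\frac12c(2\lambda)^{-8}$, with $c$ as in Lemma~\ref{lem:decode}.

\textbf{The candidate rationals:} For each $L$ in an admissible pair, let $\mc R_L$ consist of the rationals $r$ of height at most $Z$ such that a proportion at least $\gamma$ of the primes $\ell\sim L$ divide $T_r$. Suppose that $|\mc R_L|\ge2/\gamma$. By Lemma~\ref{lem:johnson} with $\Lambda=1$, there are distinct $r=u/v$ and $r'=u'/v'$ in $\mc R_L$ such that at least $\frac12\gamma^2(\log N)^2\gg(\log N)^{3/2}$ primes divide both $T_r$ and $T_{r'}$. These primes divide the nonzero integer $uv'-u'v$, contradicting Lemma~\ref{lem:divisors}. So $|\mc R_L|\ll\lambda^8$. We take $\mc R=\{0\}\cup\bigcup_L\mc R_L$.

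\textbf{The covering:} Say that $z$ and $z'$ are related if $z\in\Cl(r,z')$ for some $r\in\mc R$. This relation is reflexive and symmetric. Fix $(L,P,M)$. Among the rationals of height at most $N^{2^k+1}$ satisfying \eqref{eq:biased}, choose a maximal set $\mc F$ with no two distinct elements related.

We claim that $|\mc F|\le\exp(O(\lambda^{10}))$. Replacing $tz$ by $\lfloor tz\rfloor$ changes the average in \eqref{eq:biased} by $O(1/(LP))$. So Lemma~\ref{lem:decode} applies to the integers $\lfloor tz\rfloor$ with $\delta=1/(2\lambda)$, and here $\delta^{-4}\log L\log P\ll\lambda^{10}$. If the claim fails, there are thus distinct $z,z'\in\mc F$ such that a proportion at least $2\gamma$ of the primes $\ell\sim L$ divide
\[x=\lfloor tz\rfloor-\lfloor tz'\rfloor.\]
Write $z-z'=b/m$, where $0<|b|\le Z$ and $1\le m\le Z$. Since $|x-tb/m|<1$, we have $mx=tb-j$ for an integer $j$ with $|j|<m$. Let $r=u/v$ be the rational $j/b$. It has height at most $Z$, and
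\begin{equation}\label{eq:related}
(t-r)(z-z')=x\in\Z,\qquad|r(z-z')|=|j|/m<1.
\end{equation}
Moreover $mx=(b/v)T_r$ and $v\mid b$. Every prime dividing $x$ therefore divides $b$ or $T_r$. Only $O(\log N)$ primes divide $b$, and these form a proportion less than $\gamma$ of the $\ell\sim L$. Hence $r\in\mc R_L$. By \eqref{eq:related}, $z$ and $z'$ are related, which is a contradiction. This proves the claim.

By maximality, the clusters $\Cl(r,z_0)$ with $r\in\mc R$ and $z_0\in\mc F$ cover all the rationals under consideration. We may assume that $M$ is a positive integer not exceeding $4LP$, so there are at most $\lambda^6e^{\lambda^4}$ triples $(L,P,M)$. Taking the union over these triples finishes the proof.
\end{proof}

Two more lemmas are needed to apply the proposition. Let $\mc S_r$ be the set of positive integers whose prime factors exceeding $K$ all divide $T_r$. Call $r\in\mc R$ \emph{dominant} if
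\[\sum_{p\le N,\ p\mid T_r}\frac1p\ge\frac23\log\log N.\]
Let $\mc E$ be the union of the sets $\mc S_r$ over all $r\in\mc R$ which are not dominant.

\begin{lemma}\label{lem:dominant}
At most one $r\in\mc R$ is dominant. If $N^{1/2}\le A\le N$, then $|\mc E\cap[1,A]|\ll A/\lambda$.
\end{lemma}
\begin{proof}
If $u/v\ne u'/v'$ were both dominant, the primes dividing $uv'-u'v$ would have reciprocal sum at least $\frac13\log\log N-O(1)$. This contradicts Lemma~\ref{lem:divisors}. If $r$ is not dominant, then sieving by the primes $K<p\le A$ with $p\nmid T_r$ gives
\[|\mc S_r\cap[1,A]|\ll A(\log K)(\log N)^{-1/3}\le A\lambda^{-20}.\]
Now sum over the $O(\lambda^{10})$ choices of $r$.
\end{proof}

Let $\omega_1(n)$ and $\omega_2(n)$ count the distinct prime factors of $n$ in $(2^\lambda,2^{\lambda^2}]$ and $(2^{\lambda^3},2^{\lambda^4}]$ respectively. Define
\[\beta(a)=\frac1{(1+\omega_1(a))(1+\omega_2(a))},\qquad\nu(n)=\sum_{(L,P)}\ \sum_{\substack{\ell\sim L,\ p\sim P\\ a\ell p=n}}\beta(a).\]
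Here and below $(L,P)$ runs over the admissible pairs. We will use that
\begin{equation}\label{eq:harmonic}
\sum_{(L,P)}\ \sum_{\ell\sim L,\ p\sim P}\frac1{\ell p}\ll(\log\lambda)^2.
\end{equation}
Also, since $\ell,p\le K$, we have $a\ell p\in\mc S_r$ if and only if $a\in\mc S_r$.

\begin{lemma}\label{lem:ramare}
We have $0\le\nu\le1$ and $\sum_{n\le2N}(1-\nu(n))\ll N/\lambda$.
\end{lemma}
\begin{proof}
The sum defining $\nu(n)$ has $\omega_1(n)\omega_2(n)$ terms. Each is at most $1/(\omega_1(n)\omega_2(n))$, with equality unless $\ell^2\mid n$ or $p^2\mid n$. So $\nu(n)=1$ unless $\omega_1(n)\omega_2(n)=0$ or $n$ is divisible by the square of a prime exceeding $2^\lambda$. By Lemma~\ref{lem:sieve}, there are $O(N/\lambda)$ such $n\le2N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

In this section and the next, $k=1$ and $H=N$. We first show that there is cancellation outside one set $\mc S_r$.

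\begin{proposition}\label{prop:minor}
For every integer $t$ there is a rational $r=u/v$ with $v\le K$ and $|r|\le KN$ such that
\[\sum_{n\le N,\ n\notin\mc S_r}e(t/n)\ll N\lambda^{-1/2}.\]
\end{proposition}
\begin{proof}
If $\mc R$ has a dominant element satisfying the two stated bounds, call it $r_0$. Otherwise let $r_0=0$. Fix an admissible pair and put $A=N/(LP)$. We claim that
\begin{equation}\label{eq:few-biased}
|\{a\le A:a\notin\mc S_{r_0}\text{ and }1/a\text{ is biased}\}|\ll A/\lambda.
\end{equation}
By Lemma~\ref{lem:dominant} we may discard $\mc E$. Consider a cluster $\Cl(r,z_0)$ from Proposition~\ref{prop:main}, with $r=u/v$. Suppose that it contains $1/a$ for some $a\le A$ outside $\mc S_{r_0}\cup\mc E$. Either $a\notin\mc S_r$, or else $r$ is dominant and different from $r_0$. In the latter case $v>K$ or $|r|>KN$. Let $a'\le A$ be any positive integer with $1/a'\in\Cl(r,z_0)$.

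If $a\notin\mc S_r$ or $v>K$, then the reduced denominator $Q$ of $(t-r)/a=T_r/(va)$ exceeds $K$. Since
\[(a'-a)\frac{t-r}a=a'(t-r)\Big(\frac1a-\frac1{a'}\Big)\in\Z,\]
we have $a'\equiv a\pmod Q$. If instead $|r|>KN$, then $|a'-a|\le2A^2/|r|\le2A/K$. In either case there are $O(A/K)$ choices for $a'$. As $e^{\lambda^{11}}/K\le1/\lambda$, this proves \eqref{eq:few-biased}.

By Lemma~\ref{lem:ramare},
\[\sum_{n\le N,\ n\notin\mc S_{r_0}}e\Big(\frac tn\Big)=\sum_{(L,P)}\ \sum_{\substack{a\le N/(LP)\\ a\notin\mc S_{r_0}}}\beta(a)\sum_{\ell\sim L,\ p\sim P}1_{\ell p\le N/a}\,e\Big(\frac t{a\ell p}\Big)+O\Big(\frac N\lambda\Big).\]
The inner sum saves a factor $\lambda$ unless $1/a$ is biased. By \eqref{eq:few-biased} and \eqref{eq:harmonic}, the right side is $\ll N(\log\lambda)^2/\lambda$.
\end{proof}

On $\mc S_r$ the phase $t/n$ can be written down explicitly. The following lemma handles the resulting sums.

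\begin{lemma}\label{lem:major}
Let $x,Y\ge2$, let $1\le Q\le Y$ and $\gcd(b,Q)=1$, and let $\tau$ be real with $|\tau|\le Y$. If $g$ is multiplicative and $|g|\le1$, then
\[\sum_{\substack{m\le x\\ \gcd(m,Q)=1}}g(m)\,e\Big(\frac{b\bar m}Q+\frac{\tau x}m\Big)\ll x\Big(\max(Q,|\tau|)^{-1/4}+\frac{\log Y}{\log x}\Big).\]
\end{lemma}
\begin{proof}
Write the sum as $S=\sum_{m\le x}g(m)\phi(m)$, where $\phi(m)=0$ if $\gcd(m,Q)>1$. We have $\sum_{m\le x}\log(x/m)\ll x$. Expanding $\log m$ over prime powers and discarding multiples of $p^2$ gives
\[S\log x=\sum_{mp\le x}g(m)g(p)\phi(mp)\log p+O(x).\]
Split the primes into dyadic ranges $p\sim P$. The ranges with $P<Y^4$ or $P>x/Y^4$ contribute $O(x\log Y)$. It suffices to show that each remaining range contributes $S_P\ll x\max(Q,|\tau|)^{-1/4}$.

Put $M=x/P\ge Y^4$. By Cauchy--Schwarz in $m$,
\begin{equation}\label{eq:bilinear}
|S_P|^2\ll MP^2\,\E_{p,p'\sim P}\bigg|\sum_{m\le M'}\phi(mp)\overline{\phi(mp')}\bigg|,\qquad M'=\frac x{\max(p,p')}\le M.
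\end{equation}
The summand is the product of $e(\theta/m)$, where $\theta=\tau x(1/p-1/p')$, and the periodic function
\[1_{\gcd(m,Q)=1}\,e\big(b(\bar p-\overline{p'})\bar m/Q\big).\]
The mean of this function is a Ramanujan sum divided by $Q$, so it has modulus at most $\gcd(p-p',Q)/Q$.

Since $|\theta|\le YM$, the function $e(\theta/y)$ has total variation $O(Y^2)$ on $y\ge M/Y$. By partial summation, the inner sum in \eqref{eq:bilinear} equals the above mean times $\int_0^{M'}e(\theta/y)\,dy$, with an error $O(M/Y+QY^2)=O(M/Y)$. By the first derivative test, the integral is $\ll\min(M,M^2/|\theta|)$. The inner sum is therefore
\[\ll M\,\frac{\gcd(p-p',Q)}Q\min\Big(1,\frac P{|\tau||p-p'|}\Big)+\frac MY.\]
Now $P\ge Y^4$, so Lemma~\ref{lem:sieve} gives
\[\E_{p,p'}\gcd(p-p',Q)=\sum_{j\mid Q}\varphi(j)\,\mathbb P[p\equiv p'\ (\mathrm{mod}\ j)]\ll\sum_{j\mid Q}1\ll Q^{1/2}.\]
For $|\tau|\ge1$ it also gives $\mathbb P[|p-p'|\le P|\tau|^{-1/2}]\ll|\tau|^{-1/2}$. Use the first bound if $Q\ge|\tau|$ and the second otherwise. The average in \eqref{eq:bilinear} is then $\ll M\max(Q,|\tau|)^{-1/2}$, as required.
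\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r=u/v$ from Proposition~\ref{prop:minor}. Put $T=T_r$, $Y=K^\lambda$ and $d(n)=n/\gcd(n,T)$. Let $\mc D$ be the set of $d\le Y$ with no prime factor exceeding $K$.

If $d(n)\in\mc D$ then $n\in\mc S_r$. Conversely, let $n\in\mc S_r$. Then $d(n)\in\mc D$ unless $n$ is divisible by the square of a prime exceeding $K$, or the part of $n$ composed of primes $p\le K$ exceeds $Y$. The number of these exceptions up to $N$ is
\[\ll\frac NK+\frac N{\log Y}\sum_{p\le K}\frac{\log p}{p-1}\ll\frac N\lambda.\]
Hence
\begin{equation}\label{eq:split}
\sum_{n\le N}e(t/n)=\sum_{d\in\mc D}S_d+O(N\lambda^{-1/2}),\qquad S_d=\sum_{n\le N,\ d(n)=d}e(t/n).
\end{equation}

Fix $d\in\mc D$. If $T\ne0$, write $T=T'T''$, where $T'\ge1$ is composed of primes dividing $d$ and $\gcd(T'',d)=1$. If $T=0$, then $v=1$ and only $d=1$ occurs, and we put $T'=1$ and $T''=0$. In both cases $\gcd(T'',vd)=1$, and $d(n)=d$ exactly when $n=dT'm$ with $m\mid T''$. For such $n$,
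\[\frac tn=\frac{T''/m}{vd}+\frac rn.\]
With $x=N/(dT')$ this gives
\[S_d=\sum_{m\le x,\ m\mid T''}e\Big(\frac{T''\bar m}{vd}+\frac rN\cdot\frac xm\Big).\]
If $T'>\log N$ we bound this trivially. Otherwise $\log x\gg\log N$, and we apply Lemma~\ref{lem:major} to $g(m)=1_{m\mid T''}$, with $Y^2$ in place of $Y$. In either case
\[S_d\ll\frac Nd\Big(\max(vd,|r|/N)^{-1/4}+\frac{\lambda^{14}}{\log N}\Big).\]
The second term contributes $\ll N\lambda^{28}/\log N\le N/\lambda$ when summed over $d\le Y$.

Let $D=C_2\delta^{-5}$, where $C_2$ is a large constant. Since $\sum_{d\ge1}d^{-1}\max(d,D)^{-1/4}\ll D^{-1/5}$, the terms of \eqref{eq:split} with $\max(vd,|r|/N)>D$ contribute $O(ND^{-1/5}+N/\lambda)$. Also $\lambda^{-1/2}=o(\delta)$. So the remaining terms contribute at least $\delta N/2$ in absolute value.

It follows that $|r|\le DN$, and that some $d$ with $vd\le D$ has $|S_d|\ge\delta N/(2D)$. Every $n$ occurring in $S_d$ divides $dT=(dv)t-du$. As $dv\le D$ and $|du|=dv|r|\le D^2N$, the integers $dv$ and $du$ have the required properties.
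\end{proof}

\section{Proof of Theorems~\ref{thm:weyl}, \ref{thm:kloosterman} and~\ref{thm:density}}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
\textbf{Sufficiency:} Suppose that $(t_n/n)$ is not equidistributed. By Weyl's criterion, there are $h\ge1$ and $\delta>0$ with $|\sum_{n\le N}e(ht_n/n)|\ge\delta N$ for infinitely many $N$. For each such $N$, apply Theorem~\ref{thm:main} to an integer congruent to $ht_{N!}$ modulo $N!$.

Along a subsequence we obtain a fixed $v$, a fixed positive integer $C_\delta$, and integers $|u|\le C_\delta N$ such that $vht_n\equiv u\pmod n$ for $\gg\delta^6N$ values $n\le N$. Thus \eqref{eq:criterion} fails for the multiplier $vh$ at the lengths $C_\delta N$.

\textbf{Necessity:} Suppose that $(t_n/n)$ is equidistributed, and fix $v$. Then $(vt_n/n)$ is equidistributed, uniformly over arcs. Let $\eps$ be the reciprocal of a large integer, and cut $(\eps N,N]$ into intervals of length $\eps^3N$.

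If $|u|\le N$, then $u/n$ varies by at most $\eps$ on each interval. So each interval contains at most $(\eps+o(1))\eps^3N$ integers $n$ with $vt_n/n\equiv u/n\pmod1$, uniformly in $u$. The left side of \eqref{eq:criterion} is therefore at most $(2\eps+o(1))N$.
\end{proof}

We pass to inverses modulo $q$ by reciprocity. The next lemma holds for all values of $k$ and $H$.

\begin{lemma}\label{lem:reciprocity}
Let $X$ be a positive integer, let $q>\max(X,K)$ be prime, and let $1\le b<q$. Choose an integer $t$ with $qt\equiv-b\pmod{X!}$. Then $e(b\bar n/q)=e(t/n)+O(1/n)$ for $n\le X$. If $r=u/v$ satisfies $v\le K$ and $|u|\le q^{O(1)}$, then
\[|\mc S_r\cap[1,X]|\le\Psi(X,y)\qquad\text{for some }y\ll K+\log q.\]
\end{lemma}
\begin{proof}
The integer $(b+qt)/n$ is congruent to $b\bar n$ modulo $q$. So $b\bar n/q\equiv t/n+b/(qn)\pmod1$, which gives the first claim.

A prime $p\le X$ dividing $T_r$ also divides $vb+uq$. This integer has size $q^{O(1)}$, and it is nonzero because $q\nmid vb$. It therefore has at most $\pi(O(\log q))$ prime factors. So the elements of $\mc S_r\cap[1,X]$ are composed of primes from one set of size at most $\pi(y)$, for some $y\ll K+\log q$. Replace the $i$th smallest prime of this set by the $i$th prime. This defines an injection into the integers counted by $\Psi(X,y)$.
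\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kloosterman}]
We may assume that $N$ is large. Let $\Delta$ denote the maximum in the theorem, and note that $\lambda^{-1/2}\asymp(\log N)^{-1/200}$.

\textbf{Upper bound:} Proposition~\ref{prop:minor} and Lemma~\ref{lem:reciprocity} give
\[\Delta\le\Psi(N,y)+O(N\lambda^{-1/2}),\qquad y\ll K+\log q.\]
If $\log q\le K$, then $\Psi(N,y)$ and $\Psi(N,\log q)$ are both $\ll N\log K/\log N$, and the theorem follows.

Assume from now on that $\log q>K$. The primes in any range $[c_1\log q,c_2\log q]$, with $c_1,c_2>0$ fixed, have reciprocal sum $O(1/\log K)$. So changing the smoothness bound $\log q$ by a constant factor changes $\Psi$ by $O(N/\log K)$. This proves the upper bound.

\textbf{Lower bound:} Let $M$ be the least common multiple of the positive integers up to $\frac14\log q$, so that $M\le q^{1/3}$. Let $A_0$ be the set of divisors of $M$ in $[1,N]$. An integer counted by $\Psi(N,\frac14\log q)$ lies in $A_0$ unless it is divisible by some $p^j>\frac14\log q$ with $j\ge2$. There are $O(N/\sqrt{\log q})$ such integers. Hence
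\begin{equation}\label{eq:A0}
|A_0|=\Psi(N,\log q)+O(N/\log K).
\end{equation}

For $1\le J<q$ let $F_J(\theta)=|J^{-1}\sum_{j=1}^Je(j\theta)|^2$. Expanding the square shows that
\begin{equation}\label{eq:fejer}
\sum_{n\le N}F_J(b\bar n/q)\le\frac NJ+\Delta\qquad(1\le b<q).
\end{equation}
Take $b=M$ and $J=\lfloor q^{1/3}\rfloor$. For $n\in A_0$ we have $\|M\bar n/q\|=M/(nq)\le q^{-2/3}$, so $F_J(M\bar n/q)=1-O(q^{-1/3})$. Since $F_J\ge0$, it follows that $\Delta\ge|A_0|-O(Nq^{-1/3})$. Together with \eqref{eq:A0}, this proves the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $J=\lceil4/\eps\rceil$ and $1\le b<q$. By \eqref{eq:fejer} and Theorem~\ref{thm:kloosterman},
\[\sum_{n\in A}\big(1-F_J(b\bar n/q)\big)\ge\eps N/2.\]
Since $1-F_J(\theta)\ll J^2\|\theta\|^2$, we obtain $\sum_{n\in A}\|b\bar n/q\|^2\gg_\eps N$. As $\kappa>1$, it follows that
\[\prod_{n\in A}\Big|\frac{1+e(b\bar n/q)}2\Big|\le e^{-c_\eps N}=o(1/q)\]
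for some $c_\eps>0$. The proportion of subsets $B\subseteq A$ with $\sum_{n\in B}\bar n\equiv x\pmod q$ is therefore
\[\frac1q\sum_{b=0}^{q-1}e\Big(-\frac{bx}q\Big)\prod_{n\in A}\frac{1+e(b\bar n/q)}2=\frac{1+o(1)}q.\]

For the last assertion, note that $\log q>K$ in the present range. By \eqref{eq:A0}, the set $A_0$ has size $(\rho(\kappa)+o(1))N$. Its reciprocal subset sums are fractions $j/M$ with $0\le j\le M(1+\log N)$, so they occupy $o(q)$ classes.
\end{proof}

\section{Proof of Theorem~\ref{thm:gowers}}

We return to general $k$ and $H$. If $\mc R$ has a dominant element with denominator at most $K$, call it $r_0$. Otherwise let $r_0=0$. We prove \eqref{eq:gowers} with $\mc S=\mc S_{r_0}$.

For an admissible pair put $A=N/(LP)$ and $B=H/(LP)$, so that $A\ge B\ge K^2$. A \emph{cube} is a pair $(a,h)\in\Z\times\Z^k$ with all $|h_i|\le B$, whose vertices $a+\sigma\cdot h$, for $\sigma\in\{0,1\}^k$, all lie in $[1,2A]$. There are $O(AB^k)$ cubes. Put
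\[z(a,h)=\sum_{\sigma\in\{0,1\}^k}\frac{(-1)^{|\sigma|}}{a+\sigma\cdot h}.\]
This rational has height at most $N^{2^k+1}$.

\begin{lemma}\label{lem:cubes}
There are $O(AB^k/\lambda)$ cubes such that $a\notin\mc S$ and $z(a,h)$ is biased.
\end{lemma}
\begin{proof}
We may discard the cubes with $a\in\mc E$, by Lemma~\ref{lem:dominant}, and those with some $h_i=0$. We may also discard those in which a prime $p>K$ divides both $a$ and $\sigma\cdot h$ for some $\sigma\ne0$. Indeed, their number is
\[\ll\sum_{K<p\le2A}\frac Ap\,B^{k-1}\Big(\frac Bp+1\Big)\ll AB^k\Big(\frac1K+\frac{\log\log N}B\Big).\]
Fix a cluster $\Cl(r,z_0)$ from Proposition~\ref{prop:main}, with $r=u/v$, and put $\alpha=(t-r)z_0$. The denominator of $\alpha$ is at most $N^{O(1)}$. It suffices to show that $O(AB^ke^{-\lambda^{12}})$ of the remaining cubes with $a\notin\mc S$ satisfy
\begin{equation}\label{eq:cube-class}
(t-r)z(a,h)-\alpha\in\Z.
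\end{equation}

\textbf{The case $v\le K$:} Here $r=r_0$ or $r$ is not dominant, so $a\notin\mc S_r$. Thus $a$ has a prime factor $p>K$ with $p\nmid T_r$. No other vertex is divisible by $p$. So $p$ divides the denominator of $(t-r)z(a,h)$, and hence that of $\alpha$. There are $O(\log N)$ such primes, which gives $O(AB^k(\log N)/K)$ cubes.

\textbf{The case $v>K$:} Put $D=2^k$ and $Y=K^{1/(2D^2)}$. Fix $h$, and let $\Pi(X)=\prod_\sigma(X+\sigma\cdot h)$. The function $z(X,h)$ is a $k$-fold difference of $1/X$, so it is asymptotic to $k!\,h_1\cdots h_kX^{-k-1}$ as $X\to\infty$. Hence $\Pi(X)z(X,h)$ is an integer polynomial of degree $D-k-1$ with leading coefficient $k!\,h_1\cdots h_k$.

Suppose that \eqref{eq:cube-class} holds for $D+1$ values $a_0<\dots<a_D$ in an interval of length $Y$. The polynomial
\[F(X)=(t-r)\Pi(X)z(X,h)-\alpha\Pi(X)\]
has degree at most $D$ and takes integer values at these points. By Lagrange interpolation $VF\in\Z[X]$, where $V=\prod_{i<j}(a_j-a_i)\le K^{1/2}$. The coefficient of $X^D$ shows that $V\alpha\in\Z$. Therefore $V(t-r)\Pi(X)z(X,h)\in\Z[X]$, and its leading coefficient gives
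\[v\mid V\,k!\,h_1\cdots h_k.\]
Since $v>K$, some $i$ has $\gcd(h_i,v)\ge K^{1/(3k)}$. As $h_i\ne0$, Lemma~\ref{lem:divisors} bounds the number of such $h$ by
\[\ll B^k\sum_{d\mid v,\ d\ge K^{1/(3k)}}\frac1d\le B^kK^{-1/(3k\log\log N)}(\log N)^{O(1)}.\]
For every other $h$, condition \eqref{eq:cube-class} holds for $O(A/Y)$ values of $a$.

By \eqref{eq:parameters}, the number of cubes is $O(AB^ke^{-\lambda^{12}})$ in both cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gowers}]
Let $f(n)=1_{n\notin\mc S}\,e(t/n)$ and $I=(x,x+H]$, where $0\le x\le N$.

\textbf{Extracting two prime factors:} We have
\[\|f1_I\|_{U^k}^{2^k}=\sum_{n\in I}f(n)G(n),\qquad G(n)=\sum_{h\in\Z^k}\prod_{\sigma\ne0}\mc C^{|\sigma|}(f1_I)(n+\sigma\cdot h)\ll H^k.\]
Insert the weight $\nu(n)$ into the sum over $n$. By Lemma~\ref{lem:ramare}, the resulting error is $O(H^{k+1}/\lambda)$ on average over $x$. The new sum is
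\[\sum_{(L,P)}\ \sum_{\substack{m=\ell p\\ \ell\sim L,\ p\sim P}}\ \sum_{a\in I/m}f_m(a)G(am),\qquad f_m(a)=\beta(a)1_{a\notin\mc S}\,e\Big(\frac t{am}\Big),\]
where $I/m=(x/m,(x+H)/m]$.

In $G(am)$ write $h=mh'+b$ with $b\in\{0,\dots,m-1\}^k$. For each $b$, the sum over $a$ and $h'$ has the form in \eqref{eq:gcs}. One of the functions is $f_m1_{I/m}$. The others are bounded by $1$ and supported on intervals of length $H/m$. Summing over $b$ gives
\[\sum_{a\in I/m}f_m(a)G(am)\ll\frac{H^{k+1}}m\,W(m,x)^{1/2^k},\qquad W(m,x)=\Big(\frac mH\Big)^{k+1}\|f_m1_{I/m}\|_{U^k}^{2^k}.\]
We claim that for each admissible pair,
\begin{equation}\label{eq:W}
\E_{\ell\sim L}\E_{p\sim P}\,\frac1N\int_0^NW(\ell p,x)\,dx\ll\frac1\lambda.
\end{equation}
Given this, H\"older's inequality and \eqref{eq:harmonic} show that the average of $\|f\|_{U^k(I)}^{2^k}$ is $\ll(\log\lambda)^2\lambda^{-1/2^k}$. A second use of H\"older's inequality gives \eqref{eq:gowers}.

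\textbf{Averaging over the prime factors:} Substitute $x=my$ in \eqref{eq:W}. Since $LP<m\le4LP$ and the integrand is nonnegative, the left side is
\[\ll\frac1{AB^{k+1}}\int_0^A\E_{\ell\sim L}\E_{p\sim P}\big\|f_{\ell p}1_{(y,\,y+H/(\ell p)]}\big\|_{U^k}^{2^k}\,dy.\]
Expand the norm as a sum over cubes with all vertices in $(y,y+B]$. If $a^*$ is the largest vertex, the cube occurs exactly when $\ell p\le H/(a^*-y)$. Its contribution to the integrand therefore has modulus at most
\[1_{a\notin\mc S}\,\Big|\E_{\ell\sim L}\E_{p\sim P}\,1_{\ell p\le H/(a^*-y)}\,e\Big(\frac{t\,z(a,h)}{\ell p}\Big)\Big|.\]
This is at most $1/\lambda$ unless the cube is counted in Lemma~\ref{lem:cubes}. Each cube occurs for a set of $y$ of measure at most $B$. So the integral is $O(AB^{k+1}/\lambda)$, which proves \eqref{eq:W}.

\textbf{Inverses modulo $q$:} Take $t$ from Lemma~\ref{lem:reciprocity} with $X=2N$, and let $g(n)=e(b\bar n/q)-f(n)$. Then $|g|\le2$, and Lemmas~\ref{lem:reciprocity} and~\ref{lem:sieve} give
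\[\sum_{n\le2N}|g(n)|\ll\log N+|\mc S\cap[1,2N]|\ll N\,\frac{\log K+\log\log q}{\log N}.\]
Directly from the definition, $\|g\|_{U^k(I)}^{2^k}\ll H^{-1}\sum_{n\in I}|g(n)|$. We average over $x$ and use H\"older's inequality, the triangle inequality and \eqref{eq:gowers}. This gives \eqref{eq:gowers-q}, after decreasing $c_k$ if necessary.
\end{proof}

\end{document}
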